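# Zhikov's uniqueness problem for divergence-free drifts: fractal counterexamples and the exact threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zhikov proved that $H^1_0$ solutions of $-\Delta u+\operatorname{div}(bu)=f$ are unique when $b$ is divergence-free and in $L^2$. Whether the exponent $2$ can be lowered has remained open, even for solutions obtained by smoothing $b$. We show that it cannot, in any dimension $d\ge2$. More precisely, the condition $\int|b|^2\log^{-\alpha}(e+|b|)<\infty$ guarantees uniqueness if and only if $\alpha\le2$ when $d\ge3$, and if and only if $\alpha\le4$ when $d=2$. The counterexamples adapt the fractal contact sets that Balci, Diening and Surnachev introduced for the Lavrentiev gap. They also give non-uniqueness for the advection–diffusion equation and for the associated stochastic equation, with a time-independent drift.

## 1. Introduction

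Let $d\ge2$. Let $X$ be a bounded Lipschitz domain $\Omega\subset\mathbb R^d$ or the torus $\mathbb T^d$. Accordingly, let $V$ be $H^1_0(\Omega)$ or the space of mean-zero functions in $H^1(\mathbb T^d)$, with norm $\|\nabla u\|_2$. A *test function* is an element of $C_c^\infty(X)\cap V$. For a divergence-free field $b$ and $f\in V'$, consider

$$-\Delta u+\operatorname{div}(bu)=f,\qquad u\in V.\tag{1}$$

Our drifts belong to $L^{2-}:=\bigcap_{1\le p<2}L^p$, so $bu\in L^1$. A *weak solution* satisfies $\int(\nabla u-bu)\cdot\nabla\varphi=\langle f,\varphi\rangle$ for all test functions $\varphi$.

An *approximation solution* is a weak limit of the solutions for bounded divergence-free drifts $b_n\to b$. In our examples the $b_n$ are smooth and converge in every $L^p$ with $p<2$.

### Previous results

**Uniqueness.** Zhikov [Z] proved existence for such drifts, and uniqueness of weak solutions for $b\in L^2$. He also proved that the approximation solution is unique if $\varepsilon\|b\|_{2-\varepsilon}\to0$ as $\varepsilon\to0$. For $d=2$, Surnachev [Su] proved uniqueness of weak solutions when $\varepsilon^{1/2}\|b\|_{2-\varepsilon}$ has a finite limit.

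**Non-uniqueness.** For $d=3$, Zhikov [Z] constructed a drift with a point singularity, lying in $L^p$ for $p<3/2$, for which (1) has a solution that is not an approximation solution. Cieślak and Ożański [CO] obtained non-uniqueness on $\mathbb T^d$ by convex integration, for $d\ge4$ and $p<2(d-1)/(d+1)$.

A gap below $p=2$ thus remained in every dimension, and I know of no earlier example in the plane. The paper [CO] explicitly leaves open:

- uniqueness for $d=3$ and $3/2<p<2$;
- uniqueness of approximation solutions for $2d/(d+2)<p<2$;
- whether bounded solutions can be non-unique.

### New results

Put
$$\gamma=2\quad\text{if }d=2,\qquad\qquad \gamma=1\quad\text{if }d\ge3.$$

**Theorem 1.** *For every $d\ge2$ there is a divergence-free field $b$, compactly supported in $X$ and smooth outside a compact null set, such that*
$$\|b\|_{2-\varepsilon}\le C\varepsilon^{-\gamma}\log^7(1/\varepsilon),\qquad 0<\varepsilon\le\tfrac12,\tag{2}$$
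*and such that, for some test function $f$, problem (1) has a continuum of distinct approximation solutions. All of them are bounded and satisfy $\int|\nabla u|^2\le\int fu$.*

This answers the three questions above. The power $\gamma$ in (2) is optimal.

**Theorem 2.** *Let $X=\Omega$, and let $b\in L^{2-}$ be divergence-free with*
$$\liminf_{\varepsilon\to0}\varepsilon^{\gamma}\|b\|_{2-\varepsilon}<\infty.$$
*Then (1) has at most one weak solution.*

For $d\ge3$ this extends Zhikov's criterion to all weak solutions. For $d=2$ it improves the rates $\varepsilon^{-1}$ and $\varepsilon^{-1/2}$ above to $\varepsilon^{-2}$.

**Corollary.** *Let $\alpha\geq 0$. Weak solutions of (1) in $\Omega$ are unique for every divergence-free $b$ with*
$$\int_\Omega\frac{|b|^2}{\log^\alpha(e+|b|)}<\infty$$
*if and only if $\alpha\le2\gamma$. The same holds for approximation solutions.*

Next consider $-\operatorname{div}(\nabla u+A\nabla u)=f$ in $H^1_0(\Omega)$, with $A$ skew-symmetric. Surnachev [Su], improving [Z], proved uniqueness when $e^{c|A|}\in L^1$ for some $c>0$. The next result shows that $|A|$ cannot be replaced here by any smaller power of $|A|$.

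**Theorem 3.** *For every $d\ge2$ there are a skew-symmetric $A$ with $\exp\big(|A|/\log^5(e+|A|)\big)\in L^1(\Omega)$ and a test function $f$ for which this equation has two distinct bounded solutions in $H^1_0(\Omega)$.*

For the advection–diffusion equation, solutions in $L^\infty_tL^2_x\cap L^2_tH^1_x$ are unique when the divergence-free drift is in $L^2_{t,x}$; see [BCC]. Moerschell and Sorella [MS] gave counterexamples with time-dependent drifts in $L^\infty_tL^p_x$, and in $L^p_tL^\infty_x$, for each fixed $p<2$. Cheskidov and Liu [CL] refined the time integrability. We obtain non-uniqueness with a single time-independent drift in $L^{2-}$.

**Theorem 4.** *The drift $b$ of Theorem 1 on $\mathbb T^d$ has the following properties.*

*(a) For some smooth initial datum, $\partial_t\rho+\operatorname{div}(b\rho)=\Delta\rho$ has two distinct bounded distributional solutions with $\nabla\rho\in L^2((0,\infty)\times\mathbb T^d)$. Both are limits of classical solutions for smooth divergence-free approximations of $b$.*

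*(b) For almost every $x$, the equation $dY_t=b(Y_t)\,dt+\sqrt2\,dB_t$, $Y_0=x$, has two weak solutions with different laws $P^0_x\neq P^1_x$. Both families preserve Lebesgue measure.*

### The idea

Balci, Diening and Surnachev [BDS] spread a point singularity over a Cantor set. This produces a function $u$ and a "separating" divergence-free flux. The flux lives where $\nabla u=0$, yet it detects the change of $u$ across the Cantor set. The size of the Cantor set controls the integrability of both objects.

We use this mechanism with two additions. First, the flux is realised as a product $wb$ with $w\in H^1$, on Cantor sets of logarithmically critical size. Second, we smooth $b$ in two ways, one compatible with $u$ and one with $w$. Competing smoothings are a familiar device for the transport equation; see for example [DG].

We write $\lesssim$ for an inequality up to a constant, and $\approx$ for a two-sided one.

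## 2. A criterion for non-uniqueness

**Definition.** A field $b$ on $\mathbb R^d$ is *separating* if there are smooth divergence-free fields $b^0_n,b^1_n$, functions $u,w,w_n\in H^1$ and $g\in L^2$, and fields $F,F_n\in L^2$, all supported in one compact set, such that:

- **(S1)** $b_n^0\to b$ and $b^1_n\to b$ in $L^p$ for every $p<2$;
- **(S2)** $b^0_n\cdot\nabla u=0$;
- **(S3)** $b^1_n\cdot\nabla w_n=g+\operatorname{div}F_n$, where $w_n\to w$ in $H^1$ and $F_n\to F$ in $L^2$;
- **(S4)** $\int(gu-F\cdot\nabla u)\ne0$.

This property is preserved by translations, by dilations and by $b\mapsto-b$.

It also passes to higher dimensions. Take a nonzero $\chi\ge0$ in $C_c^\infty$ of the additional variables. Multiply $b,b_n^i,u,w,w_n$ by $\chi$, multiply $g,F,F_n$ by $\chi^2$, and give the fields zero components in the new directions. The integral in (S4) is then multiplied by $\int\chi^3>0$.

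Suppose now that all these objects are supported in a small ball of $X$. Fix $\kappa\in\{0,1\}$. Let $R^i_n:V'\to V$ be the solution operator of
$$\kappa v-\Delta v+b^i_n\cdot\nabla v=f.$$
The drift term is skew-symmetric, so the Lax–Milgram lemma gives $\|R_n^i\|\le1$. Along a subsequence, $R^i_n\to R^i$ in the weak operator topology for $i=0,1$.

**Lemma 5.** *There is a test function $f$ with $R^0f\ne R^1f$.*

*Proof.* On the torus, first subtract the means from $u,w,w_n$. This preserves (S2)–(S4), because (S3) implies $\int g=0$.

Put $\mathcal E(v,z)=\int(\nabla v\cdot\nabla z+\kappa vz)$, and define $f_*\in V'$ by
$$\langle f_*,z\rangle=\mathcal E(w,z)+\int(gz-F\cdot\nabla z).$$
Define $f_n$ in the same way with $w_n,F_n$. By (S3), $R^1_nf_n=w_n$ and $f_n\to f_*$ in $V'$. Hence $R^1f_*=w$.

Now test the equation for $v_n=R^0_nf_*$ with $u$. By (S2),
$$\int u\,b_n^0\cdot\nabla v_n=-\int v_n\,b^0_n\cdot\nabla u=0,$$
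so $\mathcal E(v_n,u)=\langle f_*,u\rangle$. In the limit,
$$\mathcal E(R^0f_*-R^1f_*,u)=\int(gu-F\cdot\nabla u)\ne0.$$
Thus $R^0\ne R^1$. Both operators are bounded, and test functions are dense in $V'$. ∎

## 3. Two Cantor sets

Let $S=\{\lfloor2^j/j^2\rfloor:j\ge8\}$ and $N_k=2^{\#(S\cap[1,k])}$. Then
$$N_k\approx k\log^2k\quad(k\ge2),\qquad\qquad\sum_k\frac1{N_k}<\infty.$$

For $D=S$ or $D=\mathbb N\setminus S$, put
$$\mathcal C=\Big\{\sum_{k\in D}\epsilon_k2^{-k}:\epsilon_k\in\{0,1\}\Big\}\subset[0,1],\qquad n_k=2^{\#(D\cap[1,k])}.$$
Thus $n_k=N_k$ in the first case and $n_k=2^k/N_k$ in the second. Let $\mu$ be the probability measure on $\mathcal C$ given by independent fair digits, and let $M(s)=\mu((-\infty,s])$.

Fixing the digits up to position $k$ gives $n_k$ events of probability $1/n_k$. They correspond to distinct closed dyadic intervals of length $2^{-k}$. Therefore
$$|\{s:\operatorname{dist}(s,\mathcal C)\le2^{-k}\}|\le3n_k2^{-k},\qquad \mu([s-2^{-k},s+2^{-k}])\le4/n_k.\tag{3}$$
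In both cases $\mathcal C$ is a compact null set containing $0$.

Let $\Phi$ be smooth and nondecreasing, with $\Phi=0$ on $(-\infty,-1]$ and $\Phi=1$ on $[1,\infty)$. As in [BDS], convolve a homogeneous profile with $\mu$:
$$h(s,r)=\int\Phi\Big(\frac{s-\sigma}r\Big)\,d\mu(\sigma),\qquad r>0.$$
This function is smooth, $0\le h\le1$, and $\int_{\mathbb R}\partial_sh\,ds=1$ for each $r$. Moreover,
$$h(s,r)=M(s)\ \text{ and }\ \nabla h(s,r)=0\qquad\text{if }r\le\operatorname{dist}(s,\mathcal C).\tag{4}$$
Differentiation gives $|\nabla h|\lesssim\mu([s-r,s+r])/r$. By (3),
$$|\nabla h|\lesssim\frac{2^k}{n_k}\mathbf 1_{\{\operatorname{dist}(s,\mathcal C)<r\}}\qquad\text{for }2^{-k-1}<r\le2^{-k}.\tag{5}$$

We also fix a smooth $\zeta:\mathbb R\to[0,1]$ with $\zeta=0$ on $(-\infty,1]$ and $\zeta=1$ on $[2,\infty)$.

## 4. The planar drift

**Proposition 6.** *There is a separating field $b=\nabla^\perp\psi$ on $\mathbb R^2$ with*
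$$\int|b|^{2-\varepsilon}\lesssim\varepsilon^{-4}\log^{14}(1/\varepsilon),\qquad 0<\varepsilon\le\tfrac12.$$

The drift consists of thin, fast vortices in the gaps of $\mathcal C$. One smoothing closes the necks between them, and the other opens the necks.

*Proof.* Take $D=S$. Use coordinates $(s,y)$, with $\nabla^\perp=(-\partial_y,\partial_s)$ and $s\in J=(-1,2)$.

Let $\delta$ be a regularised distance to $\mathcal C$ [St, Ch. VI, Theorem 2]. It is smooth off $\mathcal C$ and, after multiplication by a constant, satisfies
$$|\delta'|\lesssim1,\qquad c\operatorname{dist}(s,\mathcal C)\le\delta(s)\le\tfrac12\operatorname{dist}(s,\mathcal C).$$
In particular $\delta\le1$ on $J$. By (3),
$$|\{\delta\le2^{-k}\}|\lesssim2^{-k}k\log^2k\qquad(k\ge2).\tag{6}$$

**Step 1: the building block.** For $0<t\le1$ put
$$L=e+\log(1/t),\qquad\ell=\log L,\qquad a(t)=L\ell^4,\qquad\tau(t)=t\ell^{-4}.$$
Then $a\geq1$, $\tau\le t$, $|\tau'|\le5$ and $|a'|/a\le5/(tL)$.

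Choose $G,H\in C_c^\infty(-\frac12,\frac12)$ with $\int GH'=-1$. Let $t=t(s)\in(0,1]$ be smooth on an open subset of $J$, with $|t'|\lesssim1$. Write $\xi=y/\tau(t)$ and define
$$\Psi[t]=a(t)G(\xi),\qquad W[t]=\frac{H(\xi)}{a(t)},\qquad Q[t]=t'\,\frac{a'(t)}{a(t)}\,(GH)(\xi).$$
In $\Psi_sW_y-\Psi_yW_s$ the two terms containing $\xi_s$ cancel. What remains is
$$\nabla^\perp\Psi\cdot\nabla W=t'\frac{a'}{a\tau}(GH'+G'H)(\xi)=\partial_yQ.\tag{7}$$

The three functions vanish for $|y|\ge\tau/2$, and
$$|\Psi|+|\nabla\Psi|\lesssim\frac a\tau,\qquad|W|+|\nabla W|\lesssim\frac1{a\tau},\qquad|Q|\lesssim\frac1{tL}.$$
For $1\le p\le2$, integration in $y$ gives
$$\int_{|y|<\tau}\Big(\frac a\tau\Big)^pdy\lesssim t^{2-p}\,\frac{L^2\ell^{12}}t,\qquad\int(W^2+|\nabla W|^2+Q^2)\,dy\lesssim\frac1{tL^2\ell^4}.$$
Suppose $k\ge2$ and $t\approx2^{-k}$ on a set $I$ with $|I|\lesssim2^{-k}k\log^2k$. Then
$$\begin{aligned}
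\int_I\int_{|y|<\tau}\Big(\frac a\tau\Big)^pdy\,ds&\lesssim2^{-(2-p)k}k^3\log^{14}k,\\
\int_I\int(W^2+|\nabla W|^2+Q^2)\,dy\,ds&\lesssim\frac1{k\log^2k}.
\end{aligned}\tag{8}$$
For $p<2$ both bounds are summable in $k$.

**Step 2: the drift.** Choose $\eta,\chi\in C_c^\infty(J)$ with $\eta=1$ near $[0,1]$ and $\chi=1$ near $\operatorname{supp}\eta$. For $s\in J\setminus\mathcal C$ set
$$\psi=\eta\Psi[\delta],\qquad w=\chi W[\delta],\qquad F=(0,\eta Q[\delta]),$$
and extend by zero. Since $\psi=0$ for $|y|\ge\delta(s)/2$, it is smooth off $\mathcal C\times\{0\}$. Put $b=\nabla^\perp\psi$ there.

By (6), we may apply (8) on the dyadic level sets of $\delta$. This gives
$$\int|b|^{2-\varepsilon}\lesssim\sum_{k\ge2}2^{-\varepsilon k}k^3\log^{14}k\lesssim\varepsilon^{-4}\log^{14}(1/\varepsilon).$$
It also shows that $w$, its pointwise gradient, and $F$ are in $L^2$.

**Step 3: closing the necks.** Put $\psi^0_n=\zeta(2^n\delta)\psi\in C_c^\infty$ and $b^0_n=\nabla^\perp\psi^0_n$. We have $|\partial_s\zeta(2^n\delta)|\lesssim1/\delta\le1/\tau(\delta)$. So $\psi^0_n$ and $\nabla\psi^0_n$ are dominated by a constant times $(a/\tau)(\delta)\mathbf 1_{\{|y|<\tau(\delta)\}}$. By (8) and dominated convergence, $\psi^0_n\to\psi$ in $W^{1,p}$ for all $p<2$.

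**Step 4: opening the necks.** Put
$$\delta_n=\zeta(2^n\delta)\,\delta+\big(1-\zeta(2^n\delta)\big)2^{-n}.$$
This function is smooth and positive on $J$, and $|\delta_n'|\lesssim1$. It equals $\delta$ outside $I_n=\{\delta\le2^{1-n}\}$, and $2^{-n}\le\delta_n\le2^{1-n}$ on $I_n$. Define the smooth, compactly supported objects
$$\psi^1_n=\eta\Psi[\delta_n],\qquad b^1_n=\nabla^\perp\psi^1_n,\qquad w_n=\chi W[\delta_n],\qquad F_n=(0,\eta Q[\delta_n]).$$

They agree with $\psi,b,w,F$ outside $I_n\times\mathbb R$. On $I_n\times\mathbb R$, the norms of the new objects tend to zero by (6) and (8) with $k=n$. The norms of the old objects there are controlled by tails of the series from (8). Hence
$$\psi^1_n\to\psi\ \text{ in }W^{1,p}\ (p<2),\qquad w_n\to w\ \text{ in }H^1,\qquad F_n\to F\ \text{ in }L^2.$$
Together with Step 3, this proves (S1).

For large $n$ we have $\delta_n=\delta$ on $\operatorname{supp}\eta'$. Then (7) gives
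$$b^1_n\cdot\nabla w_n=\operatorname{div}F_n+g,\qquad g=\frac{\eta'(s)}{\tau(\delta)}\,(GH')\Big(\frac y{\tau(\delta)}\Big)\in C_c^\infty.$$
This is (S3).

**Step 5: the function $u$.** Take $\chi_1\in C_c^\infty(-1,1)$ equal to $1$ on $[-\frac12,\frac12]$, and set
$$u(s,y)=\chi(s)\chi_1(y)\,h(s,|y|).$$
By (3) and (5),
$$\int_0^1\!\!\int_{\mathbb R}|\nabla h|^2\,ds\,dr\lesssim\sum_k\Big(\frac{2^k}{N_k}\Big)^2N_k4^{-k}=\sum_k\frac1{N_k}<\infty.$$
Even reflection preserves $H^1$, so $u\in H^1$.

The objects $b^0_n$, $F$ and $g$ vanish outside the set $\{s\in\operatorname{supp}\eta\setminus\mathcal C,\ |y|<\delta(s)/2\}$. Near each point of this set, (4) shows that $u=M(s)$, which is locally constant. This gives (S2) and $F\cdot\nabla u=0$. Finally, $M=0$ for $s<0$ and $M=1$ for $s>1$, so
$$\int gu=\int\eta'M\,ds\cdot\int GH'=(-1)(-1)=1.$$
This is (S4). ∎

## 5. The three-dimensional drift

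**Proposition 7.** *There is a separating field $b$ on $\mathbb R^3$ with*
$$\int|b|^{2-\varepsilon}\lesssim\varepsilon^{-2}\log^2(1/\varepsilon),\qquad 0<\varepsilon\le\tfrac12.$$

*Proof.* Take $D=\mathbb N\setminus S$, so that $n_k=2^k/N_k$. Use cylindrical coordinates $(r,\theta,s)$, and put
$$T_k=\{2^{-k-1}<r\le2^{-k},\ \operatorname{dist}(s,\mathcal C)\le2r\},\qquad k\ge0.$$
By (3) and (5),
$$|T_k|\lesssim4^{-k}/N_k,\qquad\qquad|\nabla h|\lesssim N_k\ \text{ on }T_k.\tag{9}$$

Choose smooth $2\pi$-periodic functions $U,W,P$ of $\theta$ as follows.

- $U$ rises from $0$ to $1$ strictly inside $(0,\frac\pi2)$ and falls back strictly inside $(\pi,\frac{3\pi}2)$. It is locally constant elsewhere.
- $W(\theta)=U(\theta-\frac\pi2)$. Then $U'$ and $W'$ have disjoint supports, and $\int_0^{2\pi}UW'=1$.
- $P=0$ on $\operatorname{supp}U'$ and $P=1$ on $\operatorname{supp}W'$.

Let $\eta(r)$ be smooth, equal to $1$ for $r\le\frac14$ and to $0$ for $r\ge\frac12$. With $\zeta_n=\zeta(2^nr)$, put
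$$\psi=\eta P,\qquad\psi^0_n=\eta\zeta_nP,\qquad\psi^1_n=\eta\big(1-\zeta_n(1-P)\big),$$
$$b=\nabla\psi\times\nabla h,\qquad b^i_n=\nabla\psi^i_n\times\nabla h.$$
Each $\psi^i_n$ is constant near the axis. Hence $b^i_n$ is smooth and divergence-free. By (4), these fields have a common compact support, and $b$ is smooth off $\{r=0,\ s\in\mathcal C\}$.

We have $b^i_n\to b$ almost everywhere, and $|b|+|b^i_n|\lesssim\mathbf 1_{\{r<1/2\}}|\nabla h|/r$. By (9),
$$\int_{r<1/2}\Big(\frac{|\nabla h|}r\Big)^{2-\varepsilon}\lesssim\sum_k(2^kN_k)^{2-\varepsilon}\frac{4^{-k}}{N_k}\le\sum_k2^{-\varepsilon k}N_k\lesssim\varepsilon^{-2}\log^2(1/\varepsilon).$$
This proves the stated bound and, by dominated convergence, (S1).

Next define
$$\omega=\eta(r/2)\min\Big\{1,\Big(2-\frac{\operatorname{dist}(s,\mathcal C)}r\Big)_+\Big\},\qquad u=\omega U(\theta),\qquad w=w_n=\omega W(\theta).$$
These functions are bounded and locally Lipschitz off the axis. Their gradients are $O(2^k)$ on $T_k$ and vanish almost everywhere outside $\bigcup_kT_k$. By (9), their Dirichlet integrals are $\lesssim\sum_k1/N_k<\infty$. Almost every line in each coordinate direction misses the axis, so $u,w\in H^1$.

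The fields $b^i_n$ vanish outside the open set $\{r<\frac12,\ \operatorname{dist}(s,\mathcal C)<r\}$, on which $\omega=1$. The angular component of $b_n^i$ is $-\partial_r\psi^i_n\,\partial_sh$.

For $\theta\in\operatorname{supp}U'$ we have $\psi^0_n=0$, which gives (S2). For $\theta\in\operatorname{supp}W'$ we have $\psi^1_n=\eta$, so
$$b^1_n\cdot\nabla w=-\frac{\eta'(r)\,\partial_sh\,W'(\theta)}r=:g.$$
This is (S3) with $F_n=F=0$. Finally,
$$\int gu=-\int_0^\infty\eta'(r)\Big(\int_{\mathbb R}\partial_sh\,ds\Big)dr\cdot\int_0^{2\pi}UW'\,d\theta=1,$$
which is (S4). ∎

## 6. Proofs of the non-uniqueness theorems

**Proof of Theorem 1.** Use Proposition 6 if $d=2$ and Proposition 7 if $d\ge3$. Add variables if necessary, and rescale into a small ball of $X$. Estimate (2) follows from the propositions, since $\varepsilon^{-\varepsilon}$ is bounded.

Apply Lemma 5 with $\kappa=0$. It gives test functions $f,\varphi$ such that the numbers $c_i=\int\varphi R^if$, $i=0,1$, are different.

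For $t\in[0,1]$, let $v^t_n$ solve (1) with drift $(1-t)b^0_n+tb^1_n$. For fixed $n$ it depends continuously on $t$. Let $c$ lie strictly between $c_0$ and $c_1$. For all large $n$ there is then $t_n$ with $\int\varphi v_n^{t_n}=c$. The corresponding drifts converge to $b$ in every $L^p$, $p<2$.

The functions $v_n=v_n^{t_n}$ satisfy
$$\int|\nabla v_n|^2=\int fv_n,\qquad\|v_n\|_\infty\le C\|f\|_\infty.$$
The second estimate is the standard maximum bound for bounded divergence-free drifts, whose constant does not depend on the drift; see [Z] and, for the torus, [CO, Appendix].

A subsequence converges weakly in $V$ and weakly-$*$ in $L^\infty$. Its limit $v$ is a bounded approximation solution of (1). It satisfies the energy inequality by lower semicontinuity, and $\int\varphi v=c$. Different values of $c$ give different solutions. ∎

**Proof of Theorem 3.** Use the planar example in every dimension. Let $\chi$ be the cutoff in the additional variables from Section 2, with $\chi=1$ if $d=2$. Define $A$ by
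$$A\xi=\chi\psi\,(-\xi_2,\xi_1,0,\dots,0),$$
and define $A^i_n$ in the same way with $\psi^i_n$. Then $-\operatorname{div}(A^i_n\nabla v)=b^i_n\cdot\nabla v$. Also $A^i_n\to A$ in $L^2$, because $W^{1,1}(\mathbb R^2)\subset L^2(\mathbb R^2)$.

After rescaling into $\Omega$, we can pass to the limit in the weak formulation. The distinct bounded functions $R^0f$ and $R^1f$ therefore solve the equation with matrix $A$.

Where $\delta\approx2^{-k}$ we have $|A|\lesssim k\log^4k$, hence $|A|/\log^5(e+|A|)\lesssim k/\log k$. The corresponding part of $\{A\ne0\}$ has measure $\lesssim4^{-k}k\log^2k$. Summing over $k$ proves the exponential integrability. ∎

**Proof of Theorem 4.** (a) Take $f$ from Lemma 5 with $\kappa=1$. Let $\rho^i_n$ solve $\partial_t\rho+b^i_n\cdot\nabla\rho=\Delta\rho$ with initial datum $f$. Then
$$|\rho^i_n|\le\|f\|_\infty,\qquad\int_0^\infty\|\nabla\rho^i_n\|_2^2\,dt\le\tfrac12\|f\|_2^2,\qquad\int_0^\infty e^{-t}\rho^i_n\,dt=R^i_nf.$$
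Since $b_n^i\to b$ in $L^1$, weak-$*$ limits $\rho^i$ solve the equation with drift $b$ and datum $f$. They satisfy $\int_0^\infty e^{-t}\rho^i\,dt=R^if$, so they differ.

(b) Apply Lemma 5 to $-b$ with $\kappa=1$, and denote the resulting objects again by $R^i$ and $f$. Regard all coefficients as periodic on $\mathbb R^d$. For fixed $i$, let
$$dY^n_t=b^i_n(Y^n_t)\,dt+\sqrt2\,dB_t,$$
with $Y^n_0$ uniform on the unit cube. Then $Y^n_t$ is uniform modulo $\mathbb Z^d$ for every $t$. Hence
$$\mathbb E\Big|\int_s^tb^i_n(Y^n_\sigma)\,d\sigma\Big|^{3/2}\le|t-s|^{3/2}\|b^i_n\|_{3/2}^{3/2}.$$
By Kolmogorov's criterion, a subsequence of $(Y^n,B)$ converges in law to some $(Y,B)$. Uniform marginals pass to the limit. So does the independence of the increments of $B$ from the joint past.

Let $\tilde b$ be any continuous periodic field. Replace $b_n^i$ by $\tilde b$, pass to the limit, and then replace $\tilde b$ by $b$. This gives
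$$\mathbb E\Big[1\wedge\Big|Y_t-Y_0-\int_0^tb(Y_\sigma)\,d\sigma-\sqrt2B_t\Big|\Big]\le2t\|b-\tilde b\|_1.$$
Thus $Y$ solves the equation with drift $b$. For continuous periodic $\varphi$, passing to the limit also gives
$$\mathbb E\Big[\varphi(Y_0)\int_0^\infty e^{-t}f(Y_t)\,dt\Big]=\int\varphi R^if.$$
Conditioning on $Y_0=x$ yields weak solutions $P^i_x$ for almost every $x$. They preserve Lebesgue measure, and
$$\mathbb E^i_x\int_0^\infty e^{-t}f(Y_t)\,dt=R^if(x).$$

It remains to show that $z=R^0f-R^1f$ is nonzero almost everywhere. The singular set $Z$ of $b$ is a compact subset of a hyperplane inside a small ball, so $\mathbb T^d\setminus Z$ is connected. There $z$ is a smooth solution of $z-\Delta z-b\cdot\nabla z=0$, and it is not identically zero. By Aronszajn's theorem [A], such a solution has no zero of infinite order. A smooth function vanishes to infinite order at every density point of its zero set. Hence the zero set of $z$ is null. ∎

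## 7. Proof of Theorem 2

We use Lipschitz truncation [AF], as Surnachev did for this problem in [Su]. Let $u\in H^1_0(\Omega)$ solve (1) with $f=0$, and suppose $u\ne0$. Extend $u$ and $b$ by zero. Let $m\in L^2(\mathbb R^d)$ be the uncentred Hardy–Littlewood maximal function of $|\nabla u|$.

### Preliminaries

Outside a null set, which we discard, the standard pointwise inequalities hold (see [Su, Section 4]):
$$|u(x)-u(x')|\lesssim|x-x'|\,(m(x)+m(x')),\qquad|u(x)|\lesssim\operatorname{dist}(x,\Omega^c)\,m(x).\tag{10}$$

Every Lipschitz function $\varphi$ vanishing on $\Omega^c$ is admissible in the equations for $u$ and for $\operatorname{div}b$. To see this, mollify $\operatorname{sgn}(\varphi)(|\varphi|-\epsilon)_+$ and use dominated convergence.

Let $\beta$ be Lipschitz with $\beta(0)=0$. Then $\varphi\nabla\beta(\varphi)$ is the gradient of the admissible function $\int_0^\varphi t\beta'(t)\,dt$, so it is orthogonal to $b$. Testing the equation with $\beta(\varphi)$ therefore gives
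$$\int\nabla u\cdot\nabla\beta(\varphi)=\int(u-\varphi)\,b\cdot\nabla\beta(\varphi).\tag{11}$$

By hypothesis, for infinitely many integers $n$ there is $\varepsilon_n\in(0,1/n]$ with $\|b\|_{2-\varepsilon_n}\lesssim n^\gamma$. From now on $n$ runs through these integers. We need the following fact:

$$\text{if }\|\Theta_n\|_2\to0\text{ and }\|\Theta_n\|_q\lesssim4^n\text{ for a fixed }q>2,\text{ then }\int|b||\Theta_n|=o(n^\gamma).\tag{12}$$

Indeed, interpolation gives $\|\Theta_n\|_{(2-\varepsilon_n)'}\le\|\Theta_n\|_2^{1-\vartheta_n}\|\Theta_n\|_q^{\vartheta_n}$ with $\vartheta_n=O(1/n)$. The right side tends to zero, and Hölder's inequality proves (12).

### The case $d\ge3$

Let $T(t)=\max(-1,\min(t,1))$, $v=T(u)$ and $\tilde m=m/(1+|u|)$. Treating the cases $\max(|t|,|t'|)\le2$ and $\max(|t|,|t'|)>2$ separately, one finds
$$|T(t)-T(t')|\le\frac{6|t-t'|}{1+\max(|t|,|t'|)}.$$
Hence (10) holds with $(v,\tilde m)$ in place of $(u,m)$.

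McShane extension, followed by $T$, gives a $C\lambda$-Lipschitz function $\varphi$ with $|\varphi|\le1$ and $\varphi=v$ on $\{\tilde m\le\lambda\}\cup\Omega^c$. Use (11) with $\beta(t)=t$. Since $(u-v)\nabla v=0$ and $\nabla u\cdot\nabla v=|\nabla v|^2$, we obtain
$$\int_{\{\tilde m\le\lambda\}}|\nabla v|^2\lesssim\lambda\int_{\{\tilde m>\lambda\}}|\nabla u|+\lambda\int_{\{\tilde m>\lambda\}}(1+|u|)|b|.$$
As $\lambda\to\infty$, the left side tends to $\|\nabla v\|_2^2>0$. The first term on the right is at most $\int_{\{m>\lambda\}}m^2$, which tends to zero. So there is $c>0$ such that, for all large $k$,
$$2^k\int_{\{\tilde m>2^k\}}(1+|u|)|b|\ge c.$$

Summing over $n<k\le2n$ gives $cn\le\int|b|\Theta_n$, where
$$\Theta_n=\mathbf 1_\Omega(1+|u|)\sum_{n<k\le2n}2^k\mathbf 1_{\{\tilde m>2^k\}}\le2\min\big\{m\mathbf 1_{\{m>2^n\}},\ 4^n(1+|u|)\mathbf 1_\Omega\big\}.$$
Thus (12) applies with $q=2d/(d-2)$. It gives $cn=o(n)$, a contradiction.

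### The case $d=2$

In the plane we gain a further factor $n$ by discarding a small set of values of the test function. We first show that, outside a null set,
$$|u(x)-u(x')|\lesssim|x-x'|\sqrt{m(x)m(x')}.\tag{13}$$
This follows from Hedberg's splitting argument [H]; related inequalities are used in [BCD]. Let $B$ be a disc of radius $R=|x-x'|$ containing both points. For every $r>0$,
$$|u(x)-u_B|\lesssim\int_B\frac{|\nabla u(z)|}{|x-z|}\,dz\lesssim r\,m(x)+\frac{R^2}r\,m(x').$$
Optimising in $r$, and then exchanging $x$ and $x'$, proves (13).

For $\lambda>0$ put
$$E_\lambda=\{m>\lambda\},\qquad e(\lambda)=\lambda^2|E_\lambda|,\qquad\varrho(x)=\operatorname{dist}(x,\{m\le\lambda\}).$$
Since $m\in L^2$, we have $\sum_ke(2^k)<\infty$.

By (10), there is a $C\lambda$-Lipschitz function $\varphi$ equal to $u$ on $\{m\le\lambda\}\cup\Omega^c$. If $e(\lambda)=0$, then $u=\varphi$ and (11) gives $u=0$. So $e(\lambda)>0$. Compare $x$ with points of $\{m\le\lambda\}$ and use (13) to get
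$$|u-\varphi|\lesssim\varrho\sqrt{\lambda m}\qquad\text{a.e. on }E_\lambda.\tag{14}$$

For $K\ge1$, let
$$O=\{\lambda\varrho>Ke(\lambda)\},\qquad\Lambda=\varphi(O).$$
The set $O$ is open, so $\Lambda$ is Borel. Each disc $B(x,\varrho(x))$ lies in $E_\lambda$ up to a null set, so $\varrho$ is bounded. By the $5r$-covering lemma, there are disjoint discs $B(x_j,\varrho(x_j))$, with $x_j\in O$, whose fivefold enlargements cover $O$. Therefore
$$|\Lambda|\lesssim\sum_j\lambda\varrho(x_j)\le\frac1{Ke(\lambda)}\sum_j\lambda^2\varrho(x_j)^2\lesssim\frac1K.$$

The finite measure $I\mapsto\int_{\{u\in I\}}|\nabla u|^2$ on $\mathbb R$ is absolutely continuous, because $\nabla u=0$ almost everywhere on the preimage of a null set. We can thus fix $K$, independently of $\lambda$, so that
$$\int_{\{u\in\Lambda\}}|\nabla u|^2\le\tfrac12\|\nabla u\|_2^2.$$

Use (11) with $\beta'=\mathbf 1_{\mathbb R\setminus\Lambda}$. Then $\nabla\beta(\varphi)=0$ almost everywhere on $O$, while $\lambda\varrho\le Ke(\lambda)$ off $O$. By (14),
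$$\int_{\{m\le\lambda,\ u\notin\Lambda\}}|\nabla u|^2\lesssim\lambda\int_{E_\lambda}|\nabla u|+Ke(\lambda)\int_{E_\lambda}|b|\sqrt{\lambda m}.$$
For large $\lambda$ the left side is at least $\frac14\|\nabla u\|_2^2$. The first term on the right again tends to zero. So there is $c>0$ such that, for all large $k$,
$$e(2^k)\int_{\{m>2^k\}}|b|\sqrt{2^km}\ge c.$$

Since $\sum_ke(2^k)<\infty$, for large $n$ at least half of the integers $k\in(n,2n]$ satisfy $e(2^k)\le1/n$. Summing over these gives $cn^2/2\le\int|b|\Theta_n$, where
$$\Theta_n=\sum_{n<k\le2n}\sqrt{2^km}\,\mathbf 1_{\{m>2^k\}}\lesssim\min\big\{m\mathbf 1_{\{m>2^n\}},\ 2^n\sqrt m\big\}.$$
Now (12) applies with $q=4$. It gives $cn^2=o(n^2)$, a contradiction. ∎

### Proof of the Corollary

Let $\alpha\le2\gamma$. For $t\ge1$ we have $t^{-\varepsilon}\log^{2\gamma}(e+t)\lesssim\varepsilon^{-2\gamma}$. The integral condition therefore gives $\int|b|^{2-\varepsilon}\lesssim\varepsilon^{-2\gamma}$, and Theorem 2 applies.

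Let $\alpha>2\gamma$, and take $b$ from Theorem 1. Using (2) with $\varepsilon=2^{-j}$, we get
$$\int_{\{|b|\le2^{2^j}\}}|b|^2\le2\int|b|^{2-2^{-j}}\lesssim2^{2\gamma j}j^{14}.$$
Hence
$$\int\frac{|b|^2}{\log^\alpha(e+|b|)}\lesssim\sum_{j\geq1}2^{(2\gamma-\alpha)j}j^{14}<\infty,$$
while approximation solutions for this drift are not unique. ∎

## References

[A] N. Aronszajn, *A unique continuation theorem for solutions of elliptic partial differential equations or inequalities of second order*, J. Math. Pures Appl. 36 (1957).

[AF] E. Acerbi, N. Fusco, *An approximation lemma for $W^{1,p}$ functions*, in: Material Instabilities in Continuum Mechanics, Oxford Univ. Press, 1988.

[BCC] P. Bonicatto, G. Ciampa, G. Crippa, *Weak and parabolic solutions of advection-diffusion equations with rough velocity field*, arXiv:2306.15529.

[BCD] E. Bruè, M. Colombo, C. De Lellis, *Positive solutions of transport equations and classical nonuniqueness of characteristic curves*, Arch. Ration. Mech. Anal. 240 (2021).

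[BDS] A. Kh. Balci, L. Diening, M. Surnachev, *New examples on Lavrentiev gap using fractals*, arXiv preprint, June 2019.

[CL] A. Cheskidov, X. Liu, *Inverse energy cascade and non-uniqueness for the advection-diffusion equation*, arXiv:2610.01779.

[CO] T. Cieślak, W. S. Ożański, *A partial uniqueness result and an asymptotically sharp nonuniqueness result for the Zhikov problem on the torus*, arXiv:2106.13674.

[DG] C. De Lellis, V. Giri, *Smoothing does not give a selection principle for transport equations with bounded autonomous fields*, Ann. Math. Québec 46 (2022).

[H] L. I. Hedberg, *On certain convolution inequalities*, Proc. Amer. Math. Soc. 36 (1972).

[MS] T. Moerschell, M. Sorella, *Non-uniqueness of parabolic solutions for advection-diffusion equation*, arXiv:2410.03308.

[St] E. M. Stein, *Singular Integrals and Differentiability Properties of Functions*, Princeton Univ. Press, 1970.

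[Su] M. D. Surnachev, *On the uniqueness of a solution to a stationary convection-diffusion equation with a generalized divergence-free drift*, arXiv:1706.00389.

[Z] V. V. Zhikov, *Remarks on the uniqueness of a solution of the Dirichlet problem for second-order elliptic equations with lower-order terms*, Funct. Anal. Appl. 38 (2004).
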